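\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{titlesec}
\titleformat*{\section}{\large\scshape}
\titleformat{\subsection}[runin]{\normalsize\bfseries}{\thesubsection}{5pt}{}[.]
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Schw}{\mathcal{S}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\NN}{\mathsf{N}}
\newcommand{\eps}{\varepsilon}
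\newcommand{\dmu}{\,d\mu}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\title{The optimal distance estimate\\in the positive mass theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider an asymptotically Euclidean end of negative ADM-mass in an arbitrary Riemannian manifold of dimension $n\geq 3$.
We prove that incompleteness or negative scalar curvature occurs no farther from the end than the singularity is from the Schwarzschild end with the same mass and boundary area.
This bound is optimal, only the Schwarzschild metric attains it, and no spin condition is needed.
In particular, the distance is less than the area radius of the boundary, however close the mass is to zero.
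The proof rests on a sharp lower bound for the mass in terms of the mean curvature of an arbitrary compact boundary.
That bound also yields a Willmore inequality for manifolds of negative mass and the inequality for zero area singularities proposed by Bray and Jauregui.
\end{abstract}

\section{Introduction and main results}

The ADM-mass of an asymptotically Euclidean (AE) end is computed at infinity, and yet its sign constrains the geometry far inside the manifold.
The basic instance of this is the positive mass theorem; see Section~\ref{ss:exterior} for definitions.

\begin{thm}[Positive mass theorem]\label{thm:PMT}
A complete connected AE manifold of dimension $n\geq 3$ without boundary and with $\scal\geq 0$ has non-negative mass. The mass vanishes only for Euclidean space.
\end{thm}

This is due to Schoen and Yau~\cite{SY79} in low dimensions and to Witten~\cite{Witten} for spin manifolds.
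For general manifolds with $n\geq 8$ we rely on the work of Brendle and Wang~\cite{BW}; see also~\cite{SY22,Lohkamp,BHHSZ}.

The theorem remains true if only one end is AE and the rest of the manifold is merely complete~\cite{BC,LUY,LLU,Zhu,BW}.
So an end of negative mass cannot be continued inwards indefinitely with non-negative scalar curvature, which raises a quantitative problem.

\begin{quest}\label{q}
How far can an AE end of negative mass be continued with non-negative scalar curvature?
\end{quest}

Cecchini and Zeidler~\cite[Theorem~A]{CZ} showed that, among spin extensions, there is a finite bound which depends only on the end.
Their proof gives a radius of the form $\max\{C_1,C_2/|m|\}$, where $m$ is the mass and $C_1,C_2$ involve a weighted Poincar\'e constant of the end.
Lee, Lesourd and Unger~\cite[Corollary~1.6]{LLU} removed the spin condition for $n\leq 7$, with a radius depending on $m$ and on a weighted Sobolev norm of the metric.
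The shielding theorems of~\cite{LUY,CZ,LLU}, now available in all dimensions~\cite{Tsang}, have explicit constants, but they require a positive lower bound for the scalar curvature in some region.
To our knowledge, no sharp answer to Question~\ref{q} has been given in any dimension.

The purpose of this paper is to give one.
We call a complete connected Riemannian manifold with non-empty compact boundary an \emph{exterior manifold} if it has exactly one end and this end is AE.
The boundary may be disconnected.
Its \emph{area radius} is the number $\rho$ for which its area equals $\omega_{n-1}\rho^{n-1}$, where $\omega_{n-1}$ is the area of the unit sphere.
For $m\leq 0$, the model is the Schwarzschild manifold
\[
 \Schw_m=\Bigl((0,\infty)\times S^{n-1},\ \frac{ds^2}{1+2|m|s^{2-n}}+s^2g_{S^{n-1}}\Bigr).
\]
It is scalar-flat and has mass $m$, and $\Schw_0=\R^n\setminus\{0\}$.
We refer to the regions $\{s\geq\rho\}$ as \emph{Schwarzschild exteriors}.
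The distance from $\{s\geq\rho\}$ to the incomplete end $s=0$ is
\begin{equation}\label{eq:R}
 R_m(\rho)=\int_0^\rho\frac{ds}{\sqrt{1+2|m|s^{2-n}}}.
\end{equation}

\begin{thmx}\label{thm:A}
Let $(\E,g)$ be an exterior manifold of dimension $n\geq 3$ and mass $m<0$ whose boundary has area radius $\rho$, and put $R=R_m(\rho)$.
Let $(M,g)$ be a connected Riemannian manifold without boundary which contains $\E$ as a closed submanifold of codimension zero, and let $U=\{x\in M:\dist(x,\E)<R\}$.
Then the following conditions cannot both hold:
\begin{enumerate}
 \item[\upshape(a)] $\overline U$ is metrically complete,
 \item[\upshape(b)] $\scal_g\geq 0$ on $U$.
\end{enumerate}
\end{thmx}

The example $M=\Schw_m$ shows that $R$ cannot be decreased for any $n$, $m$ and $\rho$.
Every AE end contains an exterior manifold bounded by a coordinate sphere, so Theorem~\ref{thm:A} implies the two inextendibility results quoted above.
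By~\eqref{eq:R},
\[
 R_m(\rho)<\min\Bigl\{\rho,\ \frac2n\,\frac{\rho^{n/2}}{\sqrt{2|m|}}\Bigr\}.
\]
In particular, the radius stays bounded as $m\nearrow 0$.
Put differently, \emph{the mass of $\E$ is non-negative as soon as the closed $\rho$-neighborhood of $\E$ is complete and has non-negative scalar curvature}.

We obtain Theorem~\ref{thm:A} from the following rigidity statement, which includes the case of zero mass.

\begin{thmx}\label{thm:B}
Let $\E$, $M$, $R$ and $U$ be as in Theorem~\ref{thm:A}, but allow $m\leq 0$.
Suppose that $\scal_g\geq 0$ on $U$ and that $\{x\in M:\dist(x,\E)\leq t\}$ is complete for every $t<R$.
Then $M$ is isometric to $\R^n$, or there is an isometry $U\cong\Schw_m$ which takes $\E$ to $\{s\geq\rho\}$.
\end{thmx}

The estimates in~\cite{CZ,LUY,LLU} use Callias operators, $\mu$-bubbles or marginally trapped surfaces to bring distance into the proof of the positive mass theorem.
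Here we use the positive mass theorem only as a black box.
We first minimize area with a weight which blows up at distance $R$ from $\E$, much as the potential of a $\mu$-bubble does~\cite{GromovFour}.
This produces a hypersurface whose mean curvature is small in an integral sense.
We have no control over its topology or its intrinsic geometry, so we need a mass estimate which involves neither.

In the following, $\HH$ is the \emph{normalized} mean curvature with respect to the normal $\nu$ pointing towards infinity, and $d\mu$ is the area measure divided by $\omega_{n-1}$.
Thus the unit sphere in $\R^n$ has $\HH=1$ and total measure $1$.

\begin{thmx}\label{thm:C}
Let $(X,g)$ be an exterior manifold of dimension $n\geq 3$ with $\scal_g\geq 0$ and mass $m$.
Let $\kappa,h$ be smooth functions on $\partial X$ such that
\[
 0<\kappa\leq h,\qquad \HH\leq h,\qquad \int_{\partial X}\kappa^{n-1}\dmu\leq 1 .
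\]
Then
\begin{equation}\label{eq:C}
 m\geq\frac12\int_{\partial X}\Bigl(\kappa-\frac{h^2}{\kappa}\Bigr)\dmu .
\end{equation}
If equality holds, then $\HH=h$, $\int_{\partial X}\kappa^{n-1}\dmu=1$, and $X$ is a Schwarzschild exterior.
\end{thmx}

Every Schwarzschild exterior with $m\leq 0$ attains equality for $\kappa=1/\rho$ and $h=\HH$.
For $n=3$, this choice turns the right-hand side of~\eqref{eq:C} into the Hawking mass, which Huisken and Ilmanen~\cite{HI} bounded by $m$ for connected outer-minimizing boundaries.
Theorem~\ref{thm:C} needs neither of these hypotheses and holds in all dimensions.
On the other hand, its bound is never positive, so it does not contain the Penrose inequality.
Other choices of $\kappa$ give the following, where $\HH_+=\max\{\HH,0\}$.

\begin{corx}\label{cor:D}
Let $(X,g)$ be an exterior manifold with $\scal_g\geq 0$ and mass $m$, and let $q=2(n-1)/n$.
\begin{enumerate}
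 \item[\upshape(i)] If $\int_{\partial X}\HH_+^{n-1}\dmu\leq 1$, then $m\geq 0$.
 \item[\upshape(ii)] We have $m\geq-\frac12\bigl(\int_{\partial X}\HH_+^q\dmu\bigr)^{2/q}$.
 \item[\upshape(iii)] Let $\varphi$ be the harmonic function which vanishes on $\partial X$ and tends to $1$ at infinity, and put $\sigma=\partial_\nu\varphi/(n-2)$. Then
 \[
  m\geq 2\int_{\partial X}\sigma\dmu-2\Bigl(\int_{\partial X}\sigma^q\dmu\Bigr)^{2/q}.
 \]
\end{enumerate}
\end{corx}

Versions of (i) are known for connected boundaries in dimension three~\cite{Herzlich97,HI,Miao}.
For spin manifolds of higher dimension, Herzlich~\cite{Herzlich02} has a pointwise condition which involves the Yamabe invariant of the boundary.

For $n=3$, the last term in (iii), including its sign, is the regular mass of Bray and Jauregui~\cite{BJ}.
They define the mass of a collection of zero area singularities as the largest upper limit of this quantity along surfaces converging to the singularities.
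Hence (iii) implies their inequality $m\geq m_{\mathrm{ZAS}}$.
In~\cite{BJ} this inequality is derived from a conjecture in conformal geometry, which we neither use nor prove.
See Robbins~\cite{Robbins} for a single singularity, and~\cite{Jauregui,Kumar} for work on that conjecture.
The idea of adapting harmonic functions to a least area enclosure, which drives our proof of Theorem~\ref{thm:C}, comes from~\cite{Bray,BJ,Jauregui}.
What is different here is that we use a pair of harmonic functions, found by a fixed point argument.

Section~\ref{sec:tools} collects the tools from potential theory and geometric measure theory.
Theorem~\ref{thm:C} and Corollary~\ref{cor:D} are established in Section~\ref{sec:boundary}, and Theorems~\ref{thm:A} and~\ref{thm:B} in Section~\ref{sec:radius}.

\section{Harmonic functions and hulls in asymptotically Euclidean manifolds}\label{sec:tools}

After fixing conventions, we put the positive mass theorem into the form in which it will be applied.
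We then study a weighted obstacle problem for the area.

\subsection{Exterior manifolds and mass}\label{ss:exterior}
All metrics are smooth and $n\geq 3$.
We use the same fall-off conditions as~\cite{CZ}.

\begin{defi}
An end is \emph{asymptotically Euclidean} if $\scal_g$ is integrable on it and it has a chart onto the complement of a ball in $\R^n$ in which $\partial^\alpha(g_{ij}-\delta_{ij})=O(|x|^{-\tau-|\alpha|})$ for $|\alpha|\leq 2$ and some $\tau>(n-2)/2$.
Its \emph{mass} is
\[
 m=\frac{1}{2(n-1)\omega_{n-1}}\lim_{L\to\infty}\int_{|x|=L}\sum_{i,j}(\partial_ig_{ij}-\partial_jg_{ii})\frac{x^j}{|x|}\,dS .
\]
\end{defi}

The mass does not depend on the chart~\cite{Bartnik}.
An \emph{exterior submanifold} of a manifold with a chosen AE end is a closed submanifold of codimension zero which is an exterior manifold and contains a neighborhood of infinity in that end.
Along the boundary of an exterior manifold $X$, the unit normal $\nu$ points into $X$ and $\HH=\frac1{n-1}\Div_{\partial X}\nu$.
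This sign is opposite to the one in~\cite{CZ}.
Integrals without a domain are taken over $\partial X$.

\subsection{Harmonic functions}\label{ss:harmonic}
We recall some standard facts about an exterior manifold $X$.
If $u$ is bounded, harmonic and smooth up to the boundary, put
\[
 \NN u=-\frac{\partial_\nu u}{n-2},\qquad b(u)=\int\NN u\dmu .
\]
Then $u=u_\infty+b(u)|x|^{2-n}+o(|x|^{2-n})$ for a constant $u_\infty$.
In particular, $b(u)$ is unchanged if we pass to an exterior submanifold.
For a function $f$ on $\partial X$, let $Pf$ be its harmonic extension which tends to zero at infinity, and define
\[
 \Lambda f=\NN(Pf),\qquad Q(f)=\int f\Lambda f\dmu=\frac1{(n-2)\omega_{n-1}}\int_X|\nabla Pf|^2\,dV .
\]
The operator $\Lambda$ is symmetric and invertible, and $\Lambda 1>0$ by Hopf's lemma.

We have $P\Lambda^{-1}\psi=\int G_y\,\psi(y)\dmu(y)$, where $G_y$ is the Neumann function with pole $y\in\partial X$.
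It is positive, it is $O(\dist(\cdot,y)^{2-n})$, and $|x|^{n-2}G_y(x)\to 1$ at infinity, all uniformly in $y$.
Consequently $\Lambda^{-1}$ is a compact operator on $C^0(\partial X)$ which preserves non-negativity.
Moreover, for each $\eps>0$,
\begin{equation}\label{eq:ehrling}
 \|\Lambda^{-1}\psi\|_{C^0}\leq\eps\|\psi\|_{C^0}+C_\eps\|\psi\|_{L^1},
\end{equation}
and there is an $L_\eps$ such that
\begin{equation}\label{eq:asymp}
 Pf\leq(1+\eps)\,b(Pf)\,|x|^{2-n}\quad\text{on }\{|x|\geq L_\eps\}\quad\text{whenever }\Lambda f\geq 0 .
\end{equation}

Let $a$ and $\psi\geq 0$ be smooth, and suppose that $Q(f)-\int af^2\dmu\geq c\,Q(f)$ for some $c>0$ and all $f$.
Then $\Lambda f-af=\psi$ has a unique solution, obtained by minimization, and it is smooth.
It is non-negative because $Q(|f|)\leq Q(f)$.
If $\psi\not\equiv 0$, it is positive by Hopf's lemma.

If $u>0$ is harmonic, then integrating $|\nabla\phi|^2\geq\langle\nabla(\phi^2/u),\nabla u\rangle$ for compactly supported approximations $\phi$ of $Pf$ gives Picone's inequality
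\begin{equation}\label{eq:picone}
 Q(f)\geq\int\frac{\NN u}{u}f^2\dmu .
\end{equation}

Finally, let $w>0$ be harmonic with $w\to 1$, and put $\tilde g=w^{4/(n-2)}g$.
Then $(X,\tilde g)$ is an exterior manifold whose scalar curvature has the same sign as $\scal_g$.
Its harmonic functions are the quotients $u/w$ with $u$ harmonic for $g$, and
\begin{equation}\label{eq:conformal}
\begin{gathered}
 \tilde m=m+2b(w),\qquad d\tilde\mu=w^{\frac{2(n-1)}{n-2}}d\mu,\qquad \tilde\HH=w^{-\frac n{n-2}}(\HH w-2\NN w),\\
 \tilde\Lambda f=w^{-\frac n{n-2}}\bigl(\Lambda(wf)-f\,\NN w\bigr),\qquad \tilde Q(f)=Q(wf)-\int\frac{\NN w}{w}(wf)^2\dmu .
\end{gathered}
\end{equation}

\subsection{Mass estimates}
Hirsch and Miao deduced the next result from Theorem~\ref{thm:PMT}, by the doubling method of Bunting and Masood-ul-Alam~\cite{BM} and Bray~\cite{Bray}.

\begin{thm}[{\cite[Corollary~1.3]{HM}}]\label{thm:HM}
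Let $X$ be an exterior manifold with $\scal_g\geq 0$ and $\HH\leq\Lambda 1$.
Then $m\geq 0$, and $m=0$ only if $X$ is the complement of a round ball in $\R^n$.
\end{thm}

In~\cite{HM} the scalar curvature is required to be $O(|x|^{-n-\eps})$, but integrability suffices, as follows.
By~\eqref{eq:conformal}, the conformal factor $1+\eps P1$ makes the boundary inequality strict.
The strict inequality persists under the approximation by harmonically flat metrics in~\cite[Theorem~1.3]{LLU}, so $m\geq 0$.

If $\scal_g\not\equiv 0$, choose a smooth compactly supported $V\not\equiv 0$ with $0\leq V\leq\frac{n-2}{4(n-1)}\scal_g$.
Let $u$ and $u'$ be the solutions of $(\Delta-V)u=0$ which equal $1$ on $\partial X$ and tend to $1$ and $0$, respectively.
Then $u\leq 1$ and $u'\leq P1$.
The metric $u^{4/(n-2)}g$ has non-negative scalar curvature and strictly smaller mass, and it satisfies $\tilde\HH=\HH-2\NN u\leq\NN u'-\NN u=\tilde\Lambda 1$.
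Hence $m>0$.
So the equality case only concerns scalar-flat metrics, to which~\cite{HM} applies as stated.

We need a variant in which the boundary condition holds in the sense of quadratic forms.

\begin{prop}\label{prop:mass}
Let $X$ be an exterior manifold with $\scal_g\geq 0$, and let $w>0$ be harmonic with $w\to 1$.
Suppose that
\[
 Q(f)\geq\int\Bigl(\HH-\frac{\NN w}{w}\Bigr)f^2\dmu\qquad\text{for all }f\in C^\infty(\partial X).
\]
Then $m+2b(w)\geq 0$.
If equality holds, then $(X,w^{4/(n-2)}g)$ is the complement of a round ball in $\R^n$.
\end{prop}

\begin{proof}
By~\eqref{eq:conformal}, the hypothesis says that $\tilde Q(f)\geq\int\tilde\HH f^2\,d\tilde\mu$ for all $f$.
So we may assume $w=1$.
Then $2Q(f)-\int\HH f^2\dmu\geq Q(f)$, and there is a positive solution $f$ of
\begin{equation}\label{eq:robin}
 2\Lambda f-\HH f=\Lambda 1 .
\end{equation}
Put $u=1+P(f-1)>0$.
By~\eqref{eq:conformal} and~\eqref{eq:robin}, the metric $u^{4/(n-2)}g$ satisfies $\tilde\HH=f^{-n/(n-2)}\Lambda 1=\tilde\Lambda 1$.
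Theorem~\ref{thm:HM} gives $m\geq-2b(u)$.
Testing~\eqref{eq:robin} with $f$, we find
\[
 -b(u)=\int(1-f)\Lambda 1\dmu=Q(f-1)+\Bigl(Q(f)-\int\HH f^2\dmu\Bigr)\geq Q(f-1)\geq 0 .
\]
Hence $m\geq 0$.
If $m=0$, then $f=1$, so $\HH=\Lambda 1$ and the equality case of Theorem~\ref{thm:HM} applies.
\end{proof}

\subsection{Weighted hulls}\label{ss:hulls}
We use the basic theory of sets of finite perimeter, for which we refer to~\cite{Maggi}.
Let $X$ be an exterior manifold, enlarge it by an open collar to a manifold $X^+$, and fix $\delta>0$.
A \emph{weight} is a bounded continuous function $\Phi$ on $X$ with $\inf\Phi>0$.
The weights form a metric space under the supremum distance.
For a smooth weight and a hypersurface with unit normal $\nu$, we write
\[
 \HH_\Phi=\HH+\tfrac1{n-1}\partial_\nu\log\Phi .
\]
For $E\subseteq X$ of locally finite perimeter in $X^+$, let
\[
 \F_\Phi(E)=\int_{\partial^*E}\Phi\dmu+\frac{(n-1)\delta}{\omega_{n-1}}\vol(X\setminus E),\qquad \A(\Phi)=\inf_E\F_\Phi(E).
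\]
The reduced boundary $\partial^*E$ is taken in $X^+$, so its part on $\partial X$ is counted.
The number $\A(\Phi)$ is finite and depends continuously on $\Phi$.

Minimizers exist by compactness in $L^1_{\mathrm{loc}}$ and lower semicontinuity.
Since
\[
 \F_\Phi(E\cup E')+\F_\Phi(E\cap E')\leq\F_\Phi(E)+\F_\Phi(E'),
\]
the union of two minimizers is a minimizer.
Hence a minimizer with least $\vol(X\setminus E)$ contains all others up to null sets.
We denote it by $E_\Phi$.

Comparing a minimizer $E$ with $E\setminus B_r(x)$ and using the isoperimetric inequality gives the usual density estimate
\begin{equation}\label{eq:density}
 \vol(E\cap B_r(x))\geq cr^n\qquad\text{for }r\leq r_0\text{ and }x\in\operatorname{supp}1_E .
\end{equation}
This includes points $x\in\partial X$, and the constants are locally uniform in $\Phi$.
The analogous estimate holds for $X\setminus E$ in balls which avoid $\partial X$.
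We identify $E$ with the support of $1_E$.
Then $X\setminus E$ is bounded, because it has finite volume.
The \emph{contact set} of $\Phi$ is the compact set $C(\Phi)=E_\Phi\cap\partial X$.

\begin{lem}\label{lem:contact}
The contact set has the following properties.
\begin{enumerate}
 \item[\upshape(i)] $\int_{C(\Phi)}\Phi\dmu\leq\A(\Phi)$.
 \item[\upshape(ii)] If $\Phi_j\to\Phi$, $x_j\in C(\Phi_j)$ and $x_j\to x$, then $x\in C(\Phi)$.
 \item[\upshape(iii)] If $\Phi$ is smooth and $\Phi\HH_\Phi<-\delta$ at $x\in\partial X$, then $x\notin C(\Phi)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) At a point of $C(\Phi)$, the set $E_\Phi$ has positive lower density by~\eqref{eq:density}, and upper density at most $1/2$ in $X^+$.
So $C(\Phi)$ lies in the essential boundary of $E_\Phi$.
By Federer's theorem, the latter agrees with $\partial^*E_\Phi$ up to a $\mu$-null set.

(ii) A subsequence of $E_{\Phi_j}$ converges in $L^1_{\mathrm{loc}}$ to a minimizer $E$ of $\F_\Phi$.
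The estimate~\eqref{eq:density} passes to the limit, so $x\in E\subseteq E_\Phi$.

(iii) Put $u=\dist(\cdot,\partial X)+\dist(\cdot,x)^4$.
The vector field $W=\Phi\nabla u/|\nabla u|$ is smooth near $x$, and $\Div W=(n-1)\Phi\HH_\Phi<-(n-1)\delta$ at $x$.
The sets $O_t=\{u<t\}$ form a neighborhood basis of $x$ in $X$.
For almost every small $t$, the divergence theorem and $|W|=\Phi$ give
\[
 0\leq\omega_{n-1}\bigl(\F_\Phi(E_\Phi\setminus O_t)-\F_\Phi(E_\Phi)\bigr)\leq\int_{E_\Phi\cap O_t}\bigl(\Div W+(n-1)\delta\bigr)\,dV .
\]
The integrand is negative, so $E_\Phi\cap O_t$ is a null set.
\end{proof}

\subsection{Smoothing the hull}
For $n\geq 8$, the boundary of $E_\Phi$ may be singular.
We only need an upper bound for its mean curvature, and such a bound survives smoothing.
This observation is due to Gromov~\cite{GromovPlateau}.
We give a proof because we also have to control the area.
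The patching in it follows Richberg~\cite{Richberg}.

\begin{lem}\label{lem:smoothing}
Let $\Phi$ be a smooth weight with $C(\Phi)=\emptyset$.
For every $A>\A(\Phi)$ there is an exterior submanifold $X'\subset X$ such that $\HH_\Phi<0$ on $\partial X'$ and $\int_{\partial X'}\Phi\dmu<A$.
\end{lem}

\begin{proof}
In this proof, all metric notions refer to $\Phi^{2/(n-1)}g$.
Its area element is $\Phi$ times that of $g$, and its mean curvature is $\Phi^{-1/(n-1)}\HH_\Phi$.

Put $E=E_\Phi$.
Then $\Gamma=\partial E$ is a compact almost minimizing boundary in the interior of $X$, and $\area(\Gamma)\leq\omega_{n-1}\A(\Phi)$.
Its regular part is smooth and satisfies $\Phi\HH_\Phi=-\delta$ for the normal pointing into $E$.
So its mean curvature is at most $-2c$ for some $c>0$.
A point at which $\Gamma$ is touched by a ball is regular, since a minimizing cone which lies in a half-space is a hyperplane.

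Let $d=\dist(\cdot,\Gamma)$ on $E$.
By the Riccati equation, the mean curvature of parallel hypersurfaces increases at a rate which is bounded in terms of the Ricci curvature near $\Gamma$.
Fix $t>0$ so small that the increase over distance $2t$ is less than $c$, and put $K=\{t\leq d\leq 2t\}$.
Each point of $K$ is joined to a regular point of $\Gamma$ by a minimizing normal geodesic.
Along this geodesic the Jacobian of the normal exponential map is at most $1$.
Thus
\begin{equation}\label{eq:volK}
 \vol(K)\leq t\area(\Gamma).
\end{equation}

Fix a small $\eps>0$.
Let $y\in K$, and let $p\in\Gamma$ be a nearest point.
Bend a small piece of $\Gamma$ away from $E$, keeping it tangent at $p$, so that its second fundamental form at $p$ increases by $c/2$ times the metric.
Then $y$ lies before the first focal point of the bent piece.
The normal distance from this piece is therefore a smooth function near $y$.
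It is at least $d$, it equals $d$ at $y$, and its level sets have negative mean curvature.
Now add $\dist(\cdot,y)^4$, restrict to a small closed ball $B_y$ around $y$, and subtract a small positive constant.
We obtain a smooth function $u_y$ on $B_y$ whose level sets have negative mean curvature and which satisfies
\[
 \tfrac12\leq|du_y|\leq 1+\eps,\qquad|u_y-d|<\eps t,\qquad u_y(y)<d(y),\qquad u_y>d\ \text{ on }\partial B_y .
\]

Choose finitely many of these, denoted $(u_i,B_i)$, such that the sets $\{u_i<d\}$ cover $K$.
Let $\zeta_i$ be cut-off functions supported in the interior of $B_i$ and equal to $1$ near $\{u_i\leq d\}$.
For large $k$, define near $K$
\[
 u=-\frac1k\log\sum_i\zeta_ie^{-ku_i},\qquad p_i=\zeta_ie^{-k(u_i-u)},
\]
so that $\sum_ip_i=1$.
We have $u<d$ on $K$, while $u_i-d$ has a positive lower bound on the support of $d\zeta_i$.
So all terms which involve derivatives of the $\zeta_i$ are exponentially small in $k$.
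It follows that $|u-d|<\eps t$ and $|du|\leq 1+2\eps$ on $K$ for large $k$.
Moreover, at a point of $K$ where $du\neq 0$, the trace over $T=\ker du$ is
\[
 \tr_T\nabla^2u=\sum_ip_i\Bigl(\tr_T\nabla^2u_i-k\bigl|du_i|_T\bigr|^2\Bigr)+o(1),
\]
uniformly as $k\to\infty$.
On the compact space of hyperplanes $T$ over $B_i$, the function $\tr_T\nabla^2u_i$ is negative wherever $du_i|_T=0$.
Hence, for large $k$, every bracket is bounded above by a fixed negative constant.
The regular level sets of $u$ in $K$ therefore have negative mean curvature.

By~\eqref{eq:volK}, the coarea formula and Sard's theorem, there is a regular value $s\in((1+\eps)t,(2-\eps)t)$ with
\[
 \area(\{u=s\}\cap K)\leq\frac{1+2\eps}{1-2\eps}\area(\Gamma).
\]
This level set is a closed hypersurface in $\{t<d<2t\}$.
For small $\eps$, the unbounded component $X'$ of $\{d\geq 2t\}\cup(\{u\geq s\}\cap K)$ has the required properties.
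\end{proof}

\section{The boundary of AE manifolds of negative mass}\label{sec:boundary}

Here we prove Theorem~\ref{thm:C} and Corollary~\ref{cor:D}.
The main step is the following existence result, which makes no assumption on the scalar curvature.

\begin{thm}\label{thm:pair}
Let $X$ be an exterior manifold, and let $0\leq\beta_1<\beta_2$ be smooth functions on $\partial X$ with
\[
 \HH<\beta_1+\beta_2,\qquad\int(\beta_2-\beta_1)^{n-1}\dmu<1 .
\]
Then there are a smooth function $\chi\colon\partial X\to[0,1]$, harmonic functions $w_1,w_2\geq 1$ which tend to $1$ at infinity, and an exterior submanifold $X'\subset X$ such that
\[
 \NN w_i=\chi\beta_iw_i\quad\text{on }\partial X,\qquad\HH<\frac{\NN w_1}{w_1}+\frac{\NN w_2}{w_2}\quad\text{on }\partial X' .
\]
\end{thm}

We postpone the proof and first derive Theorem~\ref{thm:C}.
The link is an estimate for the flux of $w_1$.

\begin{lem}\label{lem:flux}
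Let $0\leq\beta_1<\beta_2$ be smooth and let $\chi\colon\partial X\to[0,1]$ be measurable.
Suppose that $w=1+Pv$ satisfies $\NN w=\chi\beta_1w$ and that $Q(v)\geq\int\chi\beta_2v^2\dmu$.
Then
\[
 b(w)\leq\int\chi\frac{\beta_1\beta_2}{\beta_2-\beta_1}\dmu .
\]
Equality implies $Q(v)=\int\chi\beta_2v^2\dmu$.
\end{lem}

\begin{proof}
We have $b(w)=\int\chi\beta_1w\dmu$ and $Q(v)=\int\chi\beta_1wv\dmu$.
Adding these gives
\[
 b(w)=\int\chi\beta_1w^2\dmu-Q(v)\leq\int\chi\bigl(\beta_1w^2-\beta_2(w-1)^2\bigr)\dmu .
\]
The maximum of the quadratic polynomial $\beta_1w^2-\beta_2(w-1)^2$ in $w$ is $\beta_1\beta_2/(\beta_2-\beta_1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
For $\eps\in(0,1)$, put $h_\eps=h+\eps$ and $\kappa_\eps=(1-\eps)\kappa$.
Apply Theorem~\ref{thm:pair} to the functions $\frac12(h_\eps-\kappa_\eps)$ and $\frac12(h_\eps+\kappa_\eps)$ to obtain $\chi_\eps$, $w_1$, $w_2$ and $X'$.
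Picone's inequality~\eqref{eq:picone} for $w_2$ on $X'$ shows that Proposition~\ref{prop:mass} applies to $X'$ and $w_1$.
Hence $m\geq-2b(w_1)$.
Picone's inequality for $w_2$ on $X$ reads
\begin{equation}\label{eq:Qeps}
 Q(f)\geq\frac12\int\chi_\eps(h_\eps+\kappa_\eps)f^2\dmu .
\end{equation}
So Lemma~\ref{lem:flux} applies to $w_1$, and we obtain
\begin{equation}\label{eq:meps}
 m\geq-\frac12\int\chi_\eps\Bigl(\frac{h_\eps^2}{\kappa_\eps}-\kappa_\eps\Bigr)\dmu .
\end{equation}
The bracket is positive and $\chi_\eps\leq 1$.
Letting $\eps\to 0$ proves~\eqref{eq:C}.

Now suppose that equality holds in~\eqref{eq:C}.
We first reduce to zero mass by a conformal change.
Put $\beta_1=\frac12(h-\kappa)$, $\beta_2=\frac12(h+\kappa)$ and $Z=\{\beta_1>0\}$.
By~\eqref{eq:meps}, $\chi_\eps\to 1$ in measure on $Z$.
Thus~\eqref{eq:Qeps} gives $Q(f)\geq\int_Z\beta_2f^2\dmu$ for all $f$.
Since $\max(\beta_1/\beta_2)<1$, the form $Q(f)-\int\beta_1f^2\dmu$ is coercive.
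So there is a smooth $v\geq 0$ such that $w=1+Pv$ satisfies $\NN w=\beta_1w$.
Put $\tilde g=w^{4/(n-2)}g$ and $\tilde\kappa=w^{-2/(n-2)}\kappa$.
Lemma~\ref{lem:flux} with $\chi=1_Z$ and~\eqref{eq:conformal} give
\[
 \tilde m\leq 0,\qquad\tilde\HH=w^{-\frac2{n-2}}(\HH-2\beta_1)\leq\tilde\kappa,\qquad\int\tilde\kappa^{n-1}d\tilde\mu=\int\kappa^{n-1}\dmu\leq 1 .
\]

Let $\lambda>0$ be the lowest eigenvalue of the problem $\tilde\Lambda\phi=\lambda\tilde\kappa\phi$.
Choose an eigenfunction with $0<\phi<1$, and put $u=1-\tilde P\phi$.
We apply~\eqref{eq:C} to the metric $u^{4/(n-2)}\tilde g$, with the functions $\kappa'=u^{-2/(n-2)}\tilde\kappa$ and $h'=\kappa'(1+2\lambda\phi/u)$.
By~\eqref{eq:conformal}, this yields
\[
 \tilde m-2\lambda\int\tilde\kappa\phi\,d\tilde\mu\geq-2\lambda\int\tilde\kappa\bigl(\phi(1-\phi)+\lambda\phi^2\bigr)\,d\tilde\mu .
\]
That is, $\tilde m\geq 2\lambda(1-\lambda)\int\tilde\kappa\phi^2\,d\tilde\mu$.
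As $\tilde m\leq 0$, we conclude that $\lambda\geq 1$, so
\begin{equation}\label{eq:spectral}
 \tilde Q(f)\geq\int\tilde\kappa f^2\,d\tilde\mu\geq\int\tilde\HH f^2\,d\tilde\mu\qquad\text{for all }f .
\end{equation}
By Proposition~\ref{prop:mass}, $\tilde m=0$ and $(X,\tilde g)$ is the complement of a round ball in $\R^n$.
There we have $\tilde\Lambda 1=\tilde\HH$, so taking $f=1$ in~\eqref{eq:spectral} forces $\tilde\kappa=\tilde\HH$.
This shows that $\HH=h$ and $\int\kappa^{n-1}\dmu=1$.

It remains to identify $w$.
By expansion in spherical harmonics, the form
\[
 \tilde Q(f)-\int\tilde\kappa f^2\,d\tilde\mu=Q(wf)-\int\beta_2(wf)^2\dmu
\]
is positive unless $f$ is constant.
Since $\tilde m=0$, equality holds in Lemma~\ref{lem:flux}, and so $Q(v)\leq\int\beta_2v^2\dmu$.
Therefore $v/w$, and hence $w$, is constant on $\partial X$.
The function $1/w$ is harmonic for the flat metric $\tilde g$, constant on the boundary sphere, and tends to $1$.
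Thus $g=(1+\frac m2|x|^{2-n})^{4/(n-2)}\tilde g$, which is a Schwarzschild exterior in isotropic coordinates.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Let $h>\HH_+$ be smooth.
In (i) and (ii), we let $h$ tend uniformly to $\HH_+$ at the end.

For (i), put $c=\max\{1,(\int h^{n-1}\dmu)^{1/(n-1)}\}$ and $\kappa=h/c$.
Then~\eqref{eq:C} gives $2m\geq(c^{-1}-c)\int h\dmu$, and $c\to 1$.

For (ii), put $I=\int h^q\dmu$ and $\kappa=I^{-1/(n-1)}h^{2/n}$, so that $\int\kappa^{n-1}\dmu=1$.
Apply~\eqref{eq:C} to smooth approximations of $\max\{h,\kappa\}$ from above.
This gives $2m\geq-\int h^2\kappa^{-1}\dmu=-I^{2/q}$.

For (iii), note that $\sigma=\Lambda 1$.
For $0<t<1$, the conformal factor $w=1-tP1$ gives
\[
 \tilde m=m-2t\int\sigma\dmu,\qquad\tilde\HH_+^q\,d\tilde\mu=\bigl((1-t)\HH+2t\sigma\bigr)_+^q\dmu .
\]
Apply (ii) to this metric and let $t\to 1$.
\end{proof}

We turn to Theorem~\ref{thm:pair}.
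We would like to take for $\chi$ the indicator function of the contact set of the weight $(w_1w_2)^{(n-1)/(n-2)}$.
The next lemma provides a substitute which depends continuously on the weight.

\begin{lem}\label{lem:selection}
For fixed $\delta>0$, there is a continuous map $\Phi\mapsto\chi_\Phi$ from the space of weights to $C^0(\partial X)$ such that each $\chi_\Phi$ is smooth and
\[
 0\leq\chi_\Phi\leq 1,\qquad\chi_\Phi=1\ \text{ on }C(\Phi),\qquad\int\chi_\Phi\Phi\dmu<\A(\Phi)+1 .
\]
\end{lem}

\begin{proof}
Given a weight $\Phi_0$, Lemma~\ref{lem:contact}(i) provides a smooth $\eta\colon\partial X\to[0,1]$ which equals $1$ near $C(\Phi_0)$ and satisfies $\int\eta\Phi_0\dmu<\A(\Phi_0)+1$.
By Lemma~\ref{lem:contact}(ii) and the continuity of $\A$, the same $\eta$ satisfies the three conditions for all $\Phi$ in a neighborhood of $\Phi_0$.
For fixed $\Phi$, the conditions are preserved under convex combinations.
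So we can combine these local choices by a locally finite partition of unity on the metric space of weights.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pair}]
Fix $0<\delta<\min(\beta_1+\beta_2-\HH)$.
For $f=(f_1,f_2)\in C^0(\partial X)^2$, define
\[
 w_i=1+P|f_i|,\qquad\Phi=(w_1w_2)^{\frac{n-1}{n-2}},\qquad T(f)=\bigl(\Lambda^{-1}(\chi_\Phi\beta_1w_1),\ \Lambda^{-1}(\chi_\Phi\beta_2w_2)\bigr).
\]
The map $T$ is continuous and compact.
By the Leray--Schauder theorem~\cite[Theorem~11.3]{GT}, it has a fixed point provided that the solutions of $f=tT(f)$ with $t\in[0,1]$ are uniformly bounded.

Let $f$ be such a solution, and put $\chi=t\chi_\Phi$.
Then $f_i\geq 0$ and $\NN w_i=\chi\beta_iw_i$, so the $w_i$ are smooth up to the boundary.
Picone's inequality for $w_2$ and Lemma~\ref{lem:flux} give
\[
 b(w_1)\leq B:=\int\frac{\beta_1\beta_2}{\beta_2-\beta_1}\dmu .
\]
Next we bound $b(w_2)$.
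Put $\gamma=(\int(\beta_2-\beta_1)^{n-1}\dmu)^{1/(n-1)}<1$.
The symmetry of $\Lambda$, H\"older's inequality and Lemma~\ref{lem:selection} yield
\begin{equation}\label{eq:wronskian}
\begin{aligned}
 b(w_2)-b(w_1)&=\int(w_1\NN w_2-w_2\NN w_1)\dmu\\
 &=\int\chi(\beta_2-\beta_1)w_1w_2\dmu\leq\gamma\bigl(\A(\Phi)+1\bigr)^{\frac{n-2}{n-1}} .
\end{aligned}
\end{equation}

We estimate $\A(\Phi)$ by comparison with a large coordinate sphere $S_L=\{|x|=L\}$.
Choose $\eps>0$ with $(1+\eps)^3\gamma<1$.
By~\eqref{eq:asymp} and $b(w_1)\leq B$, we can fix $L$, independently of $f$ and $t$, such that
\[
 \mu(S_L)^{\frac{n-2}{n-1}}\leq(1+\eps)L^{n-2},\qquad\sup_{S_L}w_1\leq 1+\eps,\qquad\sup_{S_L}w_2\leq 1+(1+\eps)L^{2-n}b(w_2).
\]
Use $\{|x|\geq L\}$ as a competitor.
Since $s\mapsto s^{(n-2)/(n-1)}$ is subadditive, we obtain
\[
 \bigl(\A(\Phi)+1\bigr)^{\frac{n-2}{n-1}}\leq(1+\eps)^3b(w_2)+C
\]
with $C$ independent of $f$ and $t$.
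Together with~\eqref{eq:wronskian}, this gives
\[
 \bigl(1-(1+\eps)^3\gamma\bigr)b(w_2)\leq B+C .
\]
Thus both norms $\|\chi\beta_iw_i\|_{L^1(\mu)}=b(w_i)$ are uniformly bounded.
Now~\eqref{eq:ehrling} gives $\|f_i\|_{C^0}\leq\frac12(1+\|f_i\|_{C^0})+C'$, which is the required bound.

So $T$ has a fixed point.
Let $w_1$, $w_2$, $\Phi$ and $\chi=\chi_\Phi$ be the associated smooth functions.
Along any hypersurface,
\begin{equation}\label{eq:HPhi}
 \HH_\Phi=\HH-\frac{\NN w_1}{w_1}-\frac{\NN w_2}{w_2} .
\end{equation}
At a point of $C(\Phi)$ we would have $\chi=1$, and hence $\HH_\Phi=\HH-\beta_1-\beta_2<-\delta$.
Since $\Phi\geq 1$, this contradicts Lemma~\ref{lem:contact}(iii).
Therefore $C(\Phi)$ is empty.
By~\eqref{eq:HPhi}, Lemma~\ref{lem:smoothing} provides the desired $X'$.
\end{proof}

\section{The optimal radius for arbitrary ends}\label{sec:radius}

It remains to prove Theorems~\ref{thm:A} and~\ref{thm:B}.
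Fix $m\leq 0$ and let $\varrho$ be the inverse function of $R_m$.
Then the metric of $\Schw_m$ is $dr^2+\varrho(r)^2g_{S^{n-1}}$ for $r\in(0,\infty)$.
Put $\kappa_m=1/\varrho$ and $h_m=\varrho'/\varrho$.
Since $(\varrho')^2=1-2m\varrho^{2-n}$, we have
\begin{equation}\label{eq:model}
 0<\kappa_m\leq h_m,\qquad\frac12\Bigl(\kappa_m-\frac{h_m^2}{\kappa_m}\Bigr)=m\,\kappa_m^{n-1},\qquad\lim_{r\to 0}h_m(r)=\infty .
\end{equation}
If $r$ is a positive smooth function on a manifold and $\Phi=\kappa_m(r)^{n-1}$, then
\begin{equation}\label{eq:Hweighted}
 \HH_\Phi=\HH-h_m(r)\,\partial_\nu r .
\end{equation}
We will use Theorem~\ref{thm:C} through the following special case.

\begin{lem}\label{lem:model}
Let $X$ be an exterior manifold with $\scal_g\geq 0$ and mass $m\leq 0$.
Let $r>0$ be a smooth function on $\partial X$, and put $a=\int\kappa_m(r)^{n-1}\dmu$.
If $\HH\leq\theta h_m(r)$ for a constant $\theta\in(0,1]$, then $\theta a\geq 1$.
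If, moreover, $a=1$, then $\HH=h_m(r)$ and $X$ is a Schwarzschild exterior.
\end{lem}

\begin{proof}
We may assume $\theta a\leq 1$.
Then $\theta^{n-1}a\leq 1$, so Theorem~\ref{thm:C} applies with $\kappa=\theta\kappa_m(r)$ and $h=\theta h_m(r)$.
By~\eqref{eq:model}, it gives $m\geq\theta am\geq m$.
Hence equality holds in Theorem~\ref{thm:C}.
In particular $\theta^{n-1}a=1$, which forces $\theta=a=1$, and all assertions follow.
\end{proof}

In the next two statements, we assume the hypotheses of Theorem~\ref{thm:B} and that $M$ is not isometric to $\R^n$.
We write
\[
 \Sigma=\partial\E,\qquad d=\dist(\cdot,\E),\qquad r=R-d,\qquad\E_t=\{d\leq t\}.
\]
Since $\E_t$ is complete for all $t<R$, the normal exponential map $\Psi\colon\Sigma\times[0,R)\to M$ in the direction away from $\E$ is defined.
By the argument of Hopf and Rinow, every point $x$ with $0<d(x)<R$ has the form $\Psi(p,d(x))$.
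In particular, $\E_t\setminus\operatorname{int}\E$ is compact for $t<R$.

\begin{prop}\label{prop:area}
Every exterior submanifold $Y$ with $\E\subseteq Y\subset U$ satisfies
\[
 \int_{\partial Y}\kappa_m(r)^{n-1}\dmu\geq 1 .
\]
\end{prop}

\begin{proof}
Suppose not.
For small $\eta>0$, choose a smooth function $\bar r$ on $M$ with
\[
 |d\bar r|\leq 1,\qquad\bigl|\bar r-(\max\{r,0\}-2\eta)\bigr|<\eta,
\]
for which $0$ is a regular value.
On $\{\bar r>0\}$, put $\Phi=\kappa_m(\bar r)^{n-1}$.
If $\eta$ is small enough, then $\bar r>\eta$ on $Y$ and $\int_{\partial Y}\Phi\dmu<1$.

For $0\leq s<\eta$, let $X_s$ be the component of $\{\bar r\geq s\}$ which contains $Y$.
It is a closed subset of $\E_{R-\eta}$.
So it is the union of $\E$ and a compact set, and it has non-negative scalar curvature.
If $\partial X_0$ were empty, then $M=X_0$ would be Euclidean by Theorem~\ref{thm:PMT}, which we have excluded.
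Hence $X_s$ is an exterior manifold for all small $s$.

As $s\to 0$, the mean curvature of $\partial X_s$ stays bounded, $\partial_\nu\bar r$ stays bounded below by a positive constant, and $h_m(s)\to\infty$.
By~\eqref{eq:Hweighted}, we can fix $s>0$ such that $\HH_\Phi<0$ on $\partial X_s$.
Note that $\Phi$ is a smooth weight on $X_s$.
Now choose $\delta>0$ so small that $\Phi\HH_\Phi<-\delta$ on $\partial X_s$ and $\F_\Phi(Y)<1$.
Lemma~\ref{lem:contact}(iii) and Lemma~\ref{lem:smoothing} yield an exterior submanifold $X'\subset X_s$ with
\[
 \HH<h_m(\bar r)\,\partial_\nu\bar r\leq h_m(\bar r)\quad\text{on }\partial X',\qquad\int_{\partial X'}\kappa_m(\bar r)^{n-1}\dmu<1 .
\]
This contradicts Lemma~\ref{lem:model}.
\end{proof}

By the choice of $R$, equality holds in Proposition~\ref{prop:area} for $Y=\E$.
We exploit this with a foliation by hypersurfaces of constant mean curvature, as in the rigidity argument of Bray, Brendle and Neves~\cite{BBN}.

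\begin{lem}\label{lem:local}
The manifold $\E$ is a Schwarzschild exterior.
Moreover, there is a $t_0>0$ such that $\Psi^*g=dt^2+\varrho(R-t)^2g_{S^{n-1}}$ on $\Sigma\times[0,t_0]$.
\end{lem}

\begin{proof}
For this proof, redefine $r$ on $\E$ as $R+\dist(\cdot,\Sigma)$.
Then $r$ and the metric $\hat g=\kappa_m(r)^2g$ are smooth near $\Sigma$.
By Proposition~\ref{prop:area}, moving $\Sigma$ away from $\E$ cannot decrease its $\hat g$-area.
The first variation formula and~\eqref{eq:Hweighted} give $\HH\leq h_m(R)$ on $\Sigma$.
By Lemma~\ref{lem:model}, $\E$ is a Schwarzschild exterior.

It follows that $\Sigma$ is connected and that $\hat g$ is a product metric on the side of $\E$.
So $\Sigma$ is minimal for $\hat g$, and its Jacobi operator is the Laplacian.
The implicit function theorem now gives a smooth family of hypersurfaces $\Sigma_\tau$, $0\leq\tau\leq\tau_0$, with $\Sigma_0=\Sigma$, which move away from $\E$ with positive normal speed and have constant $\hat g$-mean curvature $\lambda(\tau)$.
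In terms of $g$, this means
\begin{equation}\label{eq:leaves}
 \HH=h_m(r)\,\partial_\nu r+\lambda(\tau)\kappa_m(r)\qquad\text{on }\Sigma_\tau .
\end{equation}

Put $a(\tau)=\int_{\Sigma_\tau}\kappa_m(r)^{n-1}\dmu$.
Then $a(0)=1$, and $a\geq 1$ by Proposition~\ref{prop:area}.
The first variation formula gives $a'(\tau)=-\lambda(\tau)V(\tau)$ with a positive continuous function $V$.
Let $c>0$ be a lower bound for $\kappa_m(r)/h_m(r)$ near $\Sigma$, and shrink $\tau_0$ so that $c|\lambda|<1$.
If $\lambda(\tau)<0$, then~\eqref{eq:leaves} allows us to apply Lemma~\ref{lem:model} to the exterior of $\Sigma_\tau$ with $\theta=1-c|\lambda(\tau)|$.
We obtain
\[
 c|\lambda(\tau)|\leq 1-\frac1{a(\tau)}\leq a(\tau)-1 .
\]
So $a'\leq C(a-1)$, whatever the sign of $\lambda$.
Gr\"onwall's lemma shows that $a\equiv 1$, and hence $\lambda\equiv 0$.

By Lemma~\ref{lem:model} again, the exterior of $\Sigma_\tau$ is a Schwarzschild exterior and $\HH=h_m(r)$ on $\Sigma_\tau$.
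Then~\eqref{eq:leaves} gives $\partial_\nu r=1$, so $r$ is constant on $\Sigma_\tau$.
Thus $\Sigma_{\tau_0}$ is a parallel hypersurface of $\Sigma$ at some distance $t_0>0$.
Its area radius is $\varrho(R-t_0)$, because $a(\tau_0)=1$.
This proves the claim.
\end{proof}

The main theorems now follow by continuation.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Assume that $M$ is not isometric to $\R^n$.
By Lemma~\ref{lem:local}, $\E$ is a Schwarzschild exterior.
Let $T$ be the supremum of all $t_1<R$ such that $\Psi$ maps $\Sigma\times[0,t_1]$ diffeomorphically onto $\E_{t_1}\setminus\operatorname{int}\E$, with
\begin{equation}\label{eq:warped}
 d(\Psi(p,t))=t,\qquad\Psi^*g=dt^2+\varrho(R-t)^2g_{S^{n-1}} .
\end{equation}
Then $T>0$ by Lemma~\ref{lem:local}, and we have to show that $T=R$.

Suppose that $T<R$.
By continuity,~\eqref{eq:warped} holds on $\Sigma\times[0,T]$.
So $\Psi$ is an immersion of this set onto $\E_T\setminus\operatorname{int}\E$, and it is injective except possibly on $\Sigma\times\{T\}$.
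Assume that $\Psi(p,T)=\Psi(p',T)$ with $p\neq p'$.
Small half-neighborhoods of $(p,T)$ and $(p',T)$ have images with disjoint interiors.
Hence their boundary sheets are tangent with opposite normals, and their mean curvatures at the common point have a non-positive sum.
This is impossible, since both equal $h_m(R-T)>0$.

Therefore $\E_T$ is an exterior submanifold of mass $m$ whose boundary has area radius $\varrho(R-T)$.
The radius~\eqref{eq:R} associated to it is $R-T$, and $\dist(\cdot,\E_T)=\max\{d-T,0\}$.
So $\E_T$ satisfies the hypotheses of Theorem~\ref{thm:B} in place of $\E$.
Applying Lemma~\ref{lem:local} to $\E_T$ contradicts the definition of $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Suppose that (a) and (b) both hold.
For $t<R$, the set $\E_t$ is closed in $\overline U$ and hence complete.
Since $m<0$, Theorem~\ref{thm:B} shows that $U$ is isometric to $\Schw_m$.
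Consider points on a radial line in $\Schw_m$ with $s\to 0$.
They form a Cauchy sequence, which converges in $M$ by (a).
But the sectional curvature of the planes tangent to the spheres is $2ms^{-n}$, which is unbounded along this sequence.
This is a contradiction.
\end{proof}

\end{document}
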